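# A nonseparable homogeneous Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a super-reflexive Banach space of density $\aleph_1$ which is isomorphic to each of its nonseparable closed subspaces and is not isomorphic to a Hilbert space. There is a similar space in every density of uncountable cofinality.

## 1. Introduction

An infinite-dimensional Banach space $X$ will be called *homogeneous* if it is isomorphic to each of its closed subspaces with the same density character as $X$. Hilbert spaces have this property, and Banach [1] asked whether $\ell_2$ is the only separable example. The answer is yes, by the work of Gowers [4] and of Komorowski and Tomczak-Jaegermann [9], together with [5]. To our knowledge the question has remained open in every uncountable density.

We show that there the answer is different. For each cardinal $\kappa$ of uncountable cofinality we construct, in ZFC, a homogeneous super-reflexive space $E(\kappa)$ of density $\kappa$ which is not isomorphic to a Hilbert space (Theorem 7).

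The main step is Theorem 5, which says that every closed subspace of $E(\kappa)$ is isomorphic to a complemented subspace. By the theorem of Lindenstrauss and Tzafriri [10], the subspaces cannot all be complemented themselves. The closest earlier work is due to Johnson and Szankowski [6]. They found a separable non-Hilbertian space in which every subspace is isomorphic to a complemented one, and also a non-Hilbertian space with a symmetric basis all of whose subspaces have the approximation property. We need the first property in a space with a long symmetric basis. Nonseparability then supplies a complemented copy of the whole space inside every large subspace, and Pełczyński's decomposition method [11] finishes the proof.

The space is obtained from $\ell_1$ and $\ell_2$ by an interpolation construction of the kind introduced by Davis, Figiel, Johnson and Pełczyński [3] and used by Davis [2] to produce symmetric bases. The factorization in Theorem 5 is built from a backward recursion modelled on the Riccati equation of linear-quadratic control (Kalman [7]). All Banach spaces are real.

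## 2. Some remarks on positive matrices

We first show that a positive invertible operator on $\ell_2$ has a weak substitute for its inverse which is bounded on $\ell_1$. For a matrix $T$ we write $\|T\|_p$ for its operator norm on $\ell_p$. The strong continuity argument below is the one familiar from Kaplansky's density theorem [8].

**Proposition 1.** *For every $\epsilon>0$ there is an integer $M=M(\epsilon)\ge1$ with the following property. If $A$ is a self-adjoint operator on $\ell_2$ with $I\le A\le5I$, then there are commuting self-adjoint operators $R,S$ such that:*

(1) $0\le R\le I$ *and* $R^2+S^2=I$;

(2) $\|R\|_1\le M$ *and* $\|S\|_1\le M$;

(3) $|\langle ARv-v,w\rangle|\le\epsilon\|v\|_1\|w\|_1$ *and* $\langle ARv-v,Rv\rangle\le\epsilon\|v\|_1^2$ *for all $v,w\in\ell_1$.*

*Proof.* Let $A_k$ be obtained from $A$ by replacing all entries of modulus at most $1/k$ by zero. The columns of $A$ have $\ell_2$-norm at most $5$. Hence each column of $A_k$ has at most $25k^2$ nonzero entries, and $\|A_k\|_1\le25k$. Since $A_k$ is symmetric, also $\|A_k\|_2\le25k$.

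Fix a compactly supported continuous $f:\mathbb R\to[0,1]$ with $f(t)=1/t$ on $[1,5]$. Let $\Omega$ be the set of all triples $(A,v,w)$ with $A$ as in the statement and $\|v\|_1,\|w\|_1\le1$. Define uniformly bounded functions on $\Omega$ by
$$\varphi_k(A,v,w)=|\langle Af(A_k)v-v,w\rangle|+|\langle Af(A_k)v-v,f(A_k)v\rangle|.$$
We claim that $\lim_k\lim_{\mathcal U}\varphi_k=0$ for every ultrafilter $\mathcal U$ on $\Omega$.

Let $\mathcal H$ be the ultrapower of $\ell_2$ along $\mathcal U$. The families $A,A_k,v,w$, indexed by $\Omega$, induce self-adjoint operators $\mathbf A,\mathbf A_k$ and vectors $\mathbf v,\mathbf w$. Let $\mathcal D\subset\mathcal H$ be the linear span of the classes $\mathbf e$ of families of unit basis vectors, and let $\mathcal H_0$ be its closure. Then $\mathcal H_0$ is invariant under each $\mathbf A_k$. It contains $\mathbf v$ and $\mathbf w$, because a vector in the unit ball of $\ell_1$ is within $n^{-1/2}$ in $\ell_2$ of a vector with at most $n$ nonzero coordinates. Let $\hat A$ be the compression of $\mathbf A$ to $\mathcal H_0$, so that $I\le\hat A\le5I$.

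For $\mathbf e$ as above, the sequence $\mathbf A_k\mathbf e$ is bounded and has orthogonal increments, so it converges in $\mathcal H_0$. Its limit is $\hat A\mathbf e$, since $|\langle(\mathbf A-\mathbf A_k)\mathbf e,\mathbf e'\rangle|\le1/k$ for every such class $\mathbf e'$. After complexifying we therefore have, for $a\in\mathcal D$,
$$\|(\mathbf A_k\pm i)^{-1}(\hat A\pm i)a-a\|\le\|(\hat A-\mathbf A_k)a\|\to0.$$
As $(\hat A\pm i)\mathcal D$ is dense, $(\mathbf A_k\pm i)^{-1}\to(\hat A\pm i)^{-1}$ strongly on $\mathcal H_0$. The Stone–Weierstrass theorem gives $f(\mathbf A_k)\mathbf v\to\hat A^{-1}\mathbf v$. By polynomial approximation on $[-25k,25k]$, the operator $f(\mathbf A_k)$ is induced by the family $f(A_k)$. Since $\mathbf A\hat A^{-1}\mathbf v-\mathbf v$ is orthogonal to $\mathcal H_0$, the claim follows.

The claim says that $(\varphi_k)$ tends to zero pointwise on $\beta\Omega$, and hence weakly in $\ell_\infty(\Omega)$. By Mazur's theorem, some finite convex combination satisfies $\sum\lambda_k\varphi_k\le\epsilon/2$ on $\Omega$. The function $u\mapsto\langle Au-v,u\rangle$ is convex, so $R'=\sum\lambda_kf(A_k)$ satisfies (3) with $\epsilon/2$. Consequently any contraction $R$ with $\|R-R'\|_2\le\epsilon/22$ satisfies (3).

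Choose polynomials $p_k:[-25k,25k]\to[0,1]$ within $\epsilon/44$ of $f$. Choose also a polynomial $\theta:[0,1]\to[0,\pi/2]$ with $|\cos\theta(t)-t|\le\epsilon/44$. Put
$$\Theta=\theta\Big(\sum\lambda_kp_k(A_k)\Big),\qquad R=\cos\Theta,\qquad S=\sin\Theta.$$
Then (1) and (3) hold. The numbers $\lambda_k$ and the polynomials do not depend on $A$, so $\|\Theta\|_1$ is bounded in terms of $\epsilon$ alone. The power series for $R$ and $S$ now give (2). ∎

## 3. A class of symmetric spaces

Define integers $m_l,M_l,N_l$ by $m_0=N_0=1$ and
$$m_{l+1}=16^{l+1}N_lm_l^2,\qquad M_l=M(8^{-l}m_{l+1}^{-2}),\qquad N_{l+1}=3M_l^2N_l.$$
For an infinite set $\Gamma$ and $x\in\ell_2(\Gamma)$, let
$$k_l(x)=\inf_{h\in\ell_1(\Gamma)}\big(\|x-h\|_2+m_l^{-1}\|h\|_1\big),\qquad
\|x\|=\Big(\sum_{l=0}^\infty4^lk_l(x)^2\Big)^{1/2}.$$
We denote by $E(\Gamma)$ the space of all $x$ with $\|x\|<\infty$.

Each $k_l$ is a symmetric lattice norm equivalent to $\|\cdot\|_2$, and $k_l\le k_0=\|\cdot\|_2$. Thus $E(\Gamma)$ is isometric to a closed subspace of an $\ell_2$-sum of reflexive spaces, and so is reflexive. It contains the unit vectors $e_\gamma$, because $k_l(e_\gamma)\le1/m_l$. From now on $C$ denotes an absolute constant, which may change from line to line.

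For $\|x\|\le1$, let $h_l(x)$ be the restriction of $x$ to $\{\gamma:|x(\gamma)|>1/m_l\}$, and put
$$r_l(x)=\|x-h_l(x)\|_2,\qquad \tau_L(x)=2^{-L}+\sum_{l\ge L}4^lr_l(x)^2.$$
Then $h_0(x)=0$, $\|h_l(x)\|_1\le m_l$, and $h_l(x)$ has at most $m_l^2$ nonzero coordinates.

**Proposition 2.** (i) *If $\|x\|\le1$, then $\tau_0(x)\le C$ and $\tau_L(x)\to0$. Moreover, for $L\ge1$,*
$$\|x-h_L(x)\|^2\le C\Big(4^{-L}+\sum_{l\ge L-1}4^lk_l(x)^2\Big).$$
*In particular, $(e_\gamma)$ is a $1$-symmetric basis of $E(\Gamma)$.*

(ii) *$E(\Gamma)$ is super-reflexive and is not isomorphic to a Hilbert space.*

*Proof.* (i) For every $h$ we have the pointwise inequality
$$|x-h_l(x)|\le|x-h|+\min(|h|,1/m_l).\tag{4}$$
The last term has $\ell_2$-norm at most $(\|h\|_1/m_l)^{1/2}$. Taking $h$ nearly optimal for $k_{l-1}(x)\le1$, we obtain
$$r_l(x)\le k_{l-1}(x)+4^{-l}\qquad(l\ge1).$$
This gives the assertions about $\tau_L$. The remaining estimate follows from
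$$\|x-h_L(x)\|^2\le4^Lr_L(x)^2+\sum_{l\ge L}4^lk_l(x)^2.$$

(ii) Let $x=n^{-1/2}\sum_{i=1}^n\pm e_{\gamma_i}$, where the $\gamma_i$ are distinct and $n\ge m_l^2$. For every $h$,
$$1=\langle x,x\rangle\le\|x-h\|_2+m_l^{-1}\|h\|_1.$$
Hence $\|x\|\ge2^l$, and $E(\Gamma)$ does not have type 2.

Now let $k_l'(x)^2=\inf_h(\|x-h\|_2^2+m_l^{-2}\|h\|_{4/3}^2)$, so that $k_l'\le k_l$. Suppose that $\sum4^lk_l'(x)^2\le1$, and define $h_l(x)$ as before. Then $\|x\|_2^2\le2$ and $\|h_l(x)\|_1\le2m_l$. Using $\min(|h|,1/m_l)^2\le|h|^{4/3}m_l^{-2/3}$ in (4), we get
$$k_{l+1}(x)\le k_{l-1}'(x)+16^{-l/3}+2m_l/m_{l+1}\qquad(l\ge1).$$
Therefore $(\sum4^lk_l'(x)^2)^{1/2}$ is an equivalent norm. With this norm, $E(\Gamma)$ is isometric to a subspace of a quotient of the uniformly convex space $\ell_2(\ell_2(\Gamma)\oplus_2\ell_{4/3}(\Gamma))$. ∎

**Proposition 3.** *If $(u_\alpha)$ are disjointly supported vectors in the unit ball of $E(\Gamma)$, then for all finitely supported scalars $(a_\alpha)$,*
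$$\Big\|\sum a_\alpha u_\alpha\Big\|\le C\Big\|\sum a_\alpha e_\alpha\Big\|.$$

*Proof.* Suppose $\|a\|\le1$ and put $x=\sum a_\alpha u_\alpha$, so that $\|x\|_2\le1$. The vector $\sum_\alpha h_l(a)(\alpha)h_l(u_\alpha)$ has $\ell_1$-norm at most $m_l^2$. Comparing $x$ with this vector and using disjointness, we find
$$k_{l+1}(x)\le r_l(a)+\Big(\sum_\alpha a_\alpha^2r_l(u_\alpha)^2\Big)^{1/2}+16^{-l-1}.$$
Now square, multiply by $4^{l+1}$, sum over $l$, and apply Proposition 2(i). ∎

The next proposition contains the main estimate. Its proof uses the discrete Hardy inequality, valid for nonnegative $b_l$:
$$\sum_{l\ge L}4^l\Big(\sum_{s\ge l}b_s\Big)^2\le4\sum_{l\ge L}4^lb_l^2.\tag{5}$$

**Proposition 4.** *Let $F$ be a finite-dimensional subspace of $E(\Gamma)$. There are operators $U:F\to E(\mathbb N)$ and $V:E(\mathbb N)\to F$, of norm at most $C$, such that $VU=I_F$ and*
$$\sum_{l>L}4^lk_l(Ux)^2\le C\tau_L(x)\qquad(x\in F,\ \|x\|\le1,\ L\ge0).\tag{6}$$

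*Proof.* Since $F$ is supported on a countable set, we may take $\Gamma=\mathbb N$. Let $P$ be the orthogonal projection of $\ell_2$ onto $F$. Choose $J\ge1$ so that
$$\|z\|^2\le2\sum_{l\le J}4^lk_l(z)^2\qquad(z\in F).\tag{7}$$

*Step 1: a backward recursion.* Set $R_J=P$. For $l=J-1,\dots,0$, apply Proposition 1 with
$$A=I+4(I-R_{l+1}),\qquad\epsilon=8^{-l}m_{l+1}^{-2},$$
to obtain $R_l,S_l$ with $\|R_l\|_1,\|S_l\|_1\le M_l$. For $l\le J$, put $T_l=I-R_l$ and $q_l(v)=4^l\langle T_lv,v\rangle\ge0$.

If $l<J$ and $\|v\|_1,\|w\|_1\le m_{l+1}$, then
$$4^l\|T_lv\|_2^2+q_{l+1}(R_lv)\le q_l(v)+2^{-l},\tag{8}$$
$$4^l\|w-R_lv\|_2^2+q_l(v)\le4^l\|w-v\|_2^2+q_{l+1}(w)+3\cdot2^{-l}.\tag{9}$$
Indeed, the left side of (8) equals
$$4^l\big(\langle T_lv,v\rangle+\langle AR_lv-v,R_lv\rangle\big),$$
so (8) follows from (3). For (9), both parts of (3) give
$$\begin{aligned}
\|w-R_lv\|_2^2&\le\langle A(w-R_lv),w-R_lv\rangle\\
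&\le\langle Aw,w\rangle-2\langle v,w\rangle+\langle R_lv,v\rangle+3\cdot8^{-l}\\
&=\|w-v\|_2^2+4\langle T_{l+1}w,w\rangle-\langle T_lv,v\rangle+3\cdot8^{-l}.
\end{aligned}$$

Let $x\in F$ with $\|x\|\le1$, and abbreviate $h_l=h_l(x)$, $r_l=r_l(x)$. Apply (9) with $v=h_l$, $w=h_{l+1}$, and sum over $L\le l<J$. Since $q_J(h_J)=4^J\|h_J-Ph_J\|_2^2\le4^Jr_J^2$, we get
$$\sum_{L\le l<J}4^l\|h_{l+1}-R_lh_l\|_2^2\le C\tau_L(x).$$
Also $\|T_lx\|_2\le r_{l+1}+\|h_{l+1}-R_lh_l\|_2+r_l$. Therefore
$$\sum_{L\le l<J}4^l\|T_lx\|_2^2\le C\tau_L(x).\tag{10}$$

*Step 2: the factorization.* Let $H_0=\ell_2\oplus\ell_2$ and $H_{l+1}=H_l\oplus\ell_2$, with their natural coordinates. We regard $H_l$ as a subspace of $H_{l+1}$. For $l<J$, define
$$K_l=\begin{pmatrix}R_l&0\\S_l^2&R_l\end{pmatrix}:H_0\to H_0,\qquad
B_l=\begin{pmatrix}S_l\\-R_lS_l\end{pmatrix}:\ell_2\to H_0.$$
By (1), $K_lK_l^*+B_lB_l^*=I$. Define $W_l:H_l\to H_0$ by $W_0=I$ and
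$$W_{l+1}(y,t)=K_lW_ly+B_lt\qquad(y\in H_l,\ t\in\ell_2).$$
Induction gives
$$W_lW_l^*=I,\qquad\|W_l\|_1\le N_l,\qquad\|W_l^*\|_1\le N_l.$$

The reason for this choice of $K_l$ and $B_l$ is that
$$K_l^*(x,x)-(x,x)=(R_lT_lx,-T_lx),\qquad B_l^*(x,x)=S_lT_lx.$$
Since $W_{l+1}^*u=(W_l^*K_l^*u,B_l^*u)$ and $W_l^*$ is an isometry, it follows that
$$\|W_{l+1}^*(x,x)-W_l^*(x,x)\|_2=\sqrt2\,\|T_lx\|_2\qquad(x\in\ell_2).\tag{11}$$

Next define an isometry $D:H_J\to\ell_2$. Each unit basis vector of $H_l\ominus H_{l-1}$, where $H_{-1}=\{0\}$, is sent to $m_l^{-1}$ times the indicator of a set of $m_l^2$ integers. All these sets are chosen disjoint. If $\Pi_l$ is the coordinate projection of $H_J$ onto $H_l$, then
$$\|D\Pi_l\|_1\le m_l,\qquad\|D^*\|_1\le1,\qquad\|(I-\Pi_l)D^*\|_1\le m_{l+1}^{-1}.\tag{12}$$

Let $\pi:H_0\to\ell_2$ select the first component, and set
$$Ux=DW_J^*(x,x),\qquad V\xi=P\pi W_JD^*\xi.$$
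Then $VUx=x$ for $x\in F$.

*Step 3: the estimate for $U$.* Let $x\in F$ with $\|x\|\le1$, and let $l\ge0$. Put $j=\min(l,J)$. The vector $DW_j^*(h_l,h_l)$ has $\ell_1$-norm at most $2N_lm_l^2$. Comparing $Ux$ with this vector and using (11), we obtain
$$k_{l+1}(Ux)\le\sqrt2\sum_{l\le s<J}\|T_sx\|_2+\sqrt2\,r_l+2\cdot16^{-l-1}.$$
Now (5) and (10) give (6). Since $k_0(Ux)\le\sqrt2$, the case $L=0$ shows that $\|U\|\le C$.

*Step 4: the estimate for $V$.* Let $\xi\in E(\mathbb N)$ with $\|\xi\|\le1$. Put $y=D^*\xi$ and $y_l=\Pi_lD^*h_l(\xi)$ for $l\le J$. By (12),
$$\|y_l\|_1\le m_l,\qquad\|y-y_l\|_2\le r_l(\xi)+m_l/m_{l+1}.$$
Hence $\sum_{l\le J}4^l\|y-y_l\|_2^2\le C$.

Let $v_l=\pi W_ly_l$. Then $v_0=0$ and $\|v_l\|_1\le N_lm_l\le m_{l+1}$. Since $\pi K_l=R_l\pi$, we have
$$v_{l+1}=R_lv_l+g_l,\qquad\text{where }g_l=\pi W_{l+1}(y_{l+1}-y_l),$$
and $\sum_{l<J}4^l\|g_l\|_2^2\le C$.

Put $a_l=2^l\|T_lv_l\|_2$. The positivity of $T_{l+1}$ gives
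$$q_{l+1}(v_{l+1})\le q_{l+1}(R_lv_l)+2\cdot4^{l+1}\langle T_{l+1}v_{l+1},g_l\rangle.$$
Together with (8), this yields
$$a_l^2+q_{l+1}(v_{l+1})\le q_l(v_l)+2^{-l}+2^{l+2}a_{l+1}\|g_l\|_2.$$
Since $T_J$ is a projection, $q_J(v_J)=a_J^2$. Summing over $l<J$ and applying the Cauchy–Schwarz inequality, we get
$$\sum_{l\le J}a_l^2\le2+C\Big(\sum_{l\le J}a_l^2\Big)^{1/2}.$$
Thus $\sum_{l\le J}a_l^2\le C$.

Finally let $z=V\xi$. We have
$$\|v_{l+1}-v_l\|_2\le2^{-l}a_l+\|g_l\|_2,\qquad\|z-v_J\|_2\le\|y-y_J\|_2+2^{-J}a_J.$$
By (5), $\sum_{l\le J}4^l\|z-v_l\|_2^2\le C$. Moreover,
$$k_{l+2}(z)\le\|z-v_l\|_2+m_{l+1}/m_{l+2},$$
while $k_0(z),k_1(z)\le\|z\|_2\le1$. As $z\in F$, (7) gives $\|z\|\le C$. ∎

**Theorem 5.** *Every closed subspace $Z$ of $E(\Gamma)$ of infinite density $\kappa$ is isomorphic to a complemented subspace of $E(\kappa)$.*

*Proof.* Let $\mathcal F$ be the directed set of finite-dimensional subspaces of $Z$. Let $\mathcal U$ be an ultrafilter on $\mathcal F$ containing all the sets $\{F:F\supset F_0\}$. Take $U_F,V_F$ from Proposition 4, and let $\Delta=\mathbb N^{\mathcal F}/\mathcal U$ be the ultrapower of the set $\mathbb N$. For $x\in Z$ and $\delta=[n_F]\in\Delta$, define
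$$(Ux)(\delta)=\lim_{\mathcal U}(U_Fx)(n_F),\qquad Ve_\delta=\text{weak-}\lim_{\mathcal U}V_Fe_{n_F}\in Z.$$

Finitely many distinct points of $\Delta$ have distinct representatives for $\mathcal U$-almost all $F$. By symmetry of the norm, $V$ therefore extends to a bounded operator from $E(\Delta)$ to $Z$. For the same reason, every finite restriction of $Ux$ has norm at most $C\|x\|$. Taking a weak cluster point of these restrictions shows that $Ux\in E(\Delta)$ and $\|Ux\|\le C\|x\|$.

We check that $VU=I_Z$. Let $\|x\|\le1$ and $\epsilon>0$. Apply Proposition 2(i) to a fixed multiple of $U_Fx$ and use (6). This gives an integer $n$, independent of $F\ni x$, and vectors
$$a_F=\sum_{i=1}^nc_{i,F}e_{n_{i,F}}$$
with uniformly bounded coefficients, such that $\|U_Fx-a_F\|\le\epsilon$. Put
$$a=\sum_{i=1}^n\big(\lim_{\mathcal U}c_{i,F}\big)e_{[n_{i,F}]}.$$
Considering finite restrictions again, we have $\|Ux-a\|\le\epsilon$. Also $Va$ is the weak limit of $V_Fa_F$, so $\|Va-x\|\le C\epsilon$. Hence $VUx=x$.

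Every vector of $E(\Delta)$ has countable support, so $U(Z)$ is supported on a set of cardinality at most $\kappa$. Restricting $V$ to these coordinates, we see that $I_Z$ factors through $E(\kappa)$. ∎

**Remark.** In particular, $E(\mathbb N)$ has a symmetric basis and contains a complemented copy of each of its closed subspaces. All these subspaces therefore have the bounded approximation property. Thus $E(\mathbb N)$ has the properties of both examples from [6] mentioned in the introduction.

## 4. Homogeneous spaces

The cofinality of $\kappa$ enters only in the following proposition.

**Proposition 6.** *Let $Z$ be a closed subspace of $E(\Gamma)$ whose density $\kappa$ has uncountable cofinality. Then $Z$ contains a complemented copy of $E(\kappa)$.*

*Proof.* Suppose $\Gamma_0\subset\Gamma$ and $|\Gamma_0|<\kappa$. Then some nonzero vector of $Z$ vanishes on $\Gamma_0$. Otherwise, by reflexivity, the coordinate functionals indexed by $\Gamma_0$ would span a dense subspace of $Z^*$, whose density is at least $\kappa$.

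Since supports are countable, transfinite induction now gives $\kappa$ disjointly supported unit vectors $u_\alpha\in Z$. As $\kappa$ has uncountable cofinality, we may pass to a subfamily of size $\kappa$ for which there are $\eta>0$ and coordinates $\gamma_\alpha$ with $|u_\alpha(\gamma_\alpha)|\ge\eta$.

By Proposition 3, the map $e_\alpha\mapsto u_\alpha/u_\alpha(\gamma_\alpha)$ extends to a bounded operator from $E(\kappa)$ to $Z$. The contraction $z\mapsto(z(\gamma_\alpha))_{\alpha<\kappa}$ is a left inverse for it. ∎

**Theorem 7.** *Let $\kappa$ be a cardinal of uncountable cofinality. Then $E(\kappa)$ is a homogeneous super-reflexive space of density $\kappa$ which is not isomorphic to a Hilbert space. In particular, $E(\aleph_1)$ is isomorphic to each of its nonseparable closed subspaces.*

*Proof.* By Proposition 2, only homogeneity remains to be proved. Write $E=E(\kappa)$, and let $Z$ be a closed subspace of density $\kappa$. By symmetry, $E\cong E\oplus E$. Proposition 6 gives $Z\cong E\oplus Z'$ for some $Z'$, and hence
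$$Z\cong E\oplus E\oplus Z'\cong E\oplus Z.$$

For $n\ge1$, let $Z_n\subset E(\kappa\times\mathbb N)$ be the copy of $Z$ supported on $\kappa\times\{n\}$. Let $Y$ be the closed span of the $Z_n$. Restriction to $\kappa\times\{1\}$ projects $Y$ onto $Z_1$. Its kernel is the closed span of the remaining $Z_n$, which is isometric to $Y$. Thus $Y\cong Z\oplus Y$.

The space $Y$ has density $\kappa$, so Theorem 5 gives $E\cong Y\oplus Y'$ for some $Y'$. Therefore
$$E\cong Z\oplus Y\oplus Y'\cong Z\oplus E\cong Z.\qquad∎$$

**Remark.** By duality, for the same cardinals $\kappa$, the space $E(\kappa)^*$ is isomorphic to each of its quotients of density $\kappa$. Theorem 7 does not cover uncountable cardinals of countable cofinality. We do not know whether a homogeneous space of density $\aleph_\omega$ must be isomorphic to a Hilbert space.

## References

[1] S. Banach, *Théorie des opérations linéaires*, Monografie Matematyczne 1, Warsaw, 1932.

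[2] W. J. Davis, *Embedding spaces with unconditional bases*, Israel J. Math. **20** (1975), 189–191.

[3] W. J. Davis, T. Figiel, W. B. Johnson and A. Pełczyński, *Factoring weakly compact operators*, J. Funct. Anal. **17** (1974), 311–327.

[4] W. T. Gowers, *A new dichotomy for Banach spaces*, Geom. Funct. Anal. **6** (1996), 1083–1093.

[5] W. T. Gowers and B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. **6** (1993), 851–874.

[6] W. B. Johnson and A. Szankowski, *Hereditary approximation property*, Ann. of Math. **176** (2012), 1987–2001.

[7] R. E. Kalman, *Contributions to the theory of optimal control*, Bol. Soc. Mat. Mexicana **5** (1960), 102–119.

[8] I. Kaplansky, *A theorem on rings of operators*, Pacific J. Math. **1** (1951), 227–232.

[9] R. A. Komorowski and N. Tomczak-Jaegermann, *Banach spaces without local unconditional structure*, Israel J. Math. **89** (1995), 205–226; erratum, **105** (1998), 85–92.

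[10] J. Lindenstrauss and L. Tzafriri, *On the complemented subspaces problem*, Israel J. Math. **9** (1971), 263–269.

[11] A. Pełczyński, *Projections in certain Banach spaces*, Studia Math. **19** (1960), 209–228.
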